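\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BF}{\mathbb F}
\newcommand{\BG}{\mathbb G}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\A}{\alpha}
\newcommand{\G}{\Gamma}
\newcommand{\vp}{\varpi}
\newcommand{\CR}{\mathcal R}
\newcommand{\ps}[1]{\llbracket #1\rrbracket}

\title[Power operations at every height and prime]{The power operation structure on Morava $E$-theory of every height at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

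\begin{abstract}
We present the Dyer-Lashof algebra of an arbitrary Morava $E$-theory, integrally, by generators and relations. The structure constants come from factoring the $p$-series as one does for Drinfeld modules, with ordinary addition replaced by an addition with carries. For the standard formal groups of height 2 the carries can be removed, leaving a trinomial. At greater heights they cannot.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be the Morava $E$-theory of a formal group $\BG$ of height $n$ over a perfect field of characteristic $p$. It is a commutative $S$-algebra \cite{GoH}, and the extended powers give {\em power operations} on the homotopy groups of every $K(n)$-local commutative $E$-algebra. The additive power operations on $\pi_0$ form an associative ring $\G$, the {\em Dyer-Lashof algebra}. Building on work of Ando, Hopkins, and Strickland, Rezk showed that $\G$, its module $\omega=\pi_2E$, and one congruence control the whole algebraic theory of power operations \cite{cong}. He also showed that $\G$ is quadratic \cite{Koszul}. To compute with this theory one needs generators and relations for $\G$.

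At height 1 these go back to McClure \cite[Chapter IX]{BMMS}. At height 2 they have been obtained from elliptic curves. Rezk treated $p=2$ \cite{h2p2}, and Zhu treated $p=3$ \cite{p3}. For all primes, Rezk gave a presentation modulo $p$ \cite{mic}, and Zhu gave an integral one, with residue field $\overline\BF_p$ \cite{semistable}. At general height, much is known about the character of the total power operation \cite{BS}, about localizations and quotients \cite{Wu,SS}, and about the Witt filtration and trace duality \cite{Witt,Tac}. To our knowledge, however, no presentation of $\G$ has appeared at any height above 2.

Here we give a presentation for every $n$, $p$, and $\BG$ (Theorem \ref{thm:main}). It is easiest to describe when $\BG$ is the Honda formal group. In that case
\[
 E^0B\Sigma_p/I\cong W\ps{a,b_0,\dots,b_{n-2}}/(ab_0-p),
\]
where $I$ is the transfer ideal and $W$ is the ring of Witt vectors. With $b_{n-1}=1$, the Lubin-Tate parameters $u=(u_1,\dots,u_{n-1})$ and their images under the total power operation are
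\begin{equation}\label{intro}
 u=(b_{i-1})_i\boxplus(a^{p^i}b_i)_i,\qquad \psi(u)=(b_{i-1}^p)_i\boxplus(ab_i)_i.
\end{equation}
The operation $\boxplus$ is defined in the manner of Witt vector addition, with the Gross-Hopkins periods in place of ghost components (see \eqref{box}). All relations in $\G$ are obtained from \eqref{intro} by substitution, inversion, and division of power series.

\subsection{Outline of the paper}

Section \ref{sec:total} constructs $\boxplus$ and the universal isogeny of degree $p$, and so computes the total power operation. Section \ref{sec:individual} derives the commutation relations, Adem relations, and Cartan formulas, and proves the main theorem.

Section \ref{sec:poly} asks whether a change of coordinates can turn $\boxplus$ into $+$. At height 2 it can. The modular equation then becomes $d^{p+1}-hd+p=0$, and the relations become considerably shorter than those of \cite{semistable} (Theorem \ref{thm:two}). At every greater height it cannot (Theorem \ref{thm:no}). Section \ref{sec:K1} gives the $K(1)$-local operation, and the appendix works out an example at height 3.

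\begin{rmk}
At heights above 2 our structure constants are power series. Theorem \ref{thm:no} excludes the natural polynomial model, but we do not know whether some other polynomial presentation exists. We find an admissible basis for $\G$ in degree 2 only, and rely on \cite{Koszul} for the absence of further relations in higher degrees.
\end{rmk}

\begin{rmk}
Several ingredients are borrowed. With $+$ for $\boxplus$, formula \eqref{intro} is the usual description of an isogeny of Drinfeld modules \cite{Dri} by a factorization of twisted polynomials. The shape $ab_0=p$ is familiar from \cite{DR}. Extracting invariants of a deformation as limits of the coefficients of its logarithm is the method of \cite{GrH,DH}. The link between Adem relations and Dickson invariants is classical \cite{Mad,BM}, and our count of monomials in Proposition \ref{prop:comp} is similar to one in \cite{Str97}. The proof of Theorem \ref{thm:two} is modeled on the lemma of Lubin and Tate \cite{LT65}.
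\end{rmk}

\subsection{Conventions}

Let $\kappa$ be the perfect base field, $W$ its ring of Witt vectors with Frobenius $\sigma$, and $K=W[1/p]$. We assume $n\ge2$, height 1 being classical. Write $\m$ for the maximal ideal of $E_0$. Fix a uniformizer $\vp$ of $\BZ_p$, for instance $p$, and put
\[
 \pi_k=\vp-\vp^{p^k},\qquad N_m=\frac{p^m-1}{p-1},\qquad N=N_n.
\]
A {\em $\star$-isomorphism} of formal group laws over a local ring is one that reduces to the identity over the residue field. Operations act on the left, as in \cite{h2p2}. We use the following results.

\begin{enumerate}[(F1)]
\item \cite{LT66} Let $F$ be a lift of $\BG$ to $W\ps{u_1,\dots,u_{n-1}}$ with $[\vp]_F(T)\equiv u_iT^{p^i}$ modulo $(p,u_1,\dots,u_{i-1},T^{p^i+1})$ for $0<i<n$. Then every lift of $\BG$ to a complete Noetherian local $W$-algebra is uniquely $\star$-isomorphic to a unique specialization of $F$.

\item \cite{Str97,Str98,AHS}, \cite[Theorem B]{cong} The ring $S_{p^r}=E^0B\Sigma_{p^r}/I$ classifies subgroups of order $p^r$ of $F$, or equivalently isogenies deforming the $p^r$-power Frobenius of $\BG$. It is free over $E_0$, and its rank is the number of subgroups of order $p^r$ in $(\BQ_p/\BZ_p)^n$. The total power operation $E_0\to S_{p^r}$ classifies the target of the universal isogeny, and on $E^0\mathbb{CP}^\infty$ it is pullback along that isogeny. We have $\G=\bigoplus_r\G[r]$ with $\G[r]=\operatorname{Hom}_{E_0}(S_{p^r},E_0)$. The product is dual to composition of isogenies, and the coproduct is dual to multiplication in $S_{p^r}$.

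\item \cite[Main Theorem and Proposition 4.10]{Koszul} The ring $\G$ is generated over $E_0$ by $\G[1]$, and its relations are generated by the kernel of $\G[1]\otimes_{E_0}\G[1]\to\G[2]$.
\end{enumerate}
We also recall that $S_p$ is the ring of $\BF_p^\times$-invariants in the regular local ring $E_0\ps T/([\vp]_F(T)/T)$. In particular it is a domain of dimension $n$.

\section{Total power operations}\label{sec:total}

\subsection{A family of formal group laws and a universal deformation}

Let $x=(x_i)_{i\ge1}$ and $y=(y_i)_{i\ge1}$ be sequences of variables. Define $\ell_k=\ell_k(x,y)$ by $\ell_0=1$ and
\begin{equation}\label{rec}
 \pi_k\ell_k=\sum_{i=1}^k\ell_{k-i}\big(x_i^{p^{k-i}}+y_i^{p^{k-i}}\big).
\end{equation}
For $y=0$ and $\vp=p$ this is Araki's recursion. Its solution is a sum over chains,
\begin{equation}\label{chains}
 \ell_k(x,y)=\sum_{0=k_0<\dots<k_r=k}\ \prod_{j=1}^r\frac{x_{i_j}^{p^{k_{j-1}}}+y_{i_j}^{p^{k_{j-1}}}}{\pi_{k_j}},
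\end{equation}
where the numbers $i_j=k_j-k_{j-1}$ are the {\em steps} of the chain. In terms of $\ell(T)=\sum_k\ell_kT^{p^k}$, the recursion says that
\begin{equation}\label{fe}
 \vp\,\ell(T)=\ell(\vp T)+\sum_{i\ge1}\big(\ell(x_iT^{p^i})+\ell(y_iT^{p^i})\big).
\end{equation}
Let $F_{x,y}$ be the formal group law with logarithm $\ell$. By \eqref{fe}, the law $G=F_{x,y}$ satisfies
\begin{equation}\label{pseries}
 [\vp]_G(T)=\vp T+_G{\sum_{i\ge1}}^G\big(x_iT^{p^i}+_Gy_iT^{p^i}\big).
\end{equation}

\begin{lem}\label{lem:int}
The law $F_{x,y}$ is defined over $\BZ_p[x,y]$, and $F_{x,0}$ is universal among $p$-typical laws over $\BZ_p$-algebras.
\end{lem}

\begin{proof}
Define Hazewinkel's parameters $H_k\in\BQ_p[x,y]$ of $G=F_{x,y}$ by $p\ell_k=\sum_{i=1}^k\ell_{k-i}H_i^{p^{k-i}}$. They are the images of polynomial generators for the ring carrying the universal $p$-typical law \cite{Haz}. Since $\pi_k/p$ is a unit, both claims follow from
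\[
 (\pi_k/p)H_k\in x_k+y_k+\BZ_p[x_i,y_i: i<k],
\]
which we prove by induction.

Let $G'$ be the law with parameters $H_1,\dots,H_{k-1},0,0,\dots$. It is defined over $\BZ_p[x_i,y_i:i<k]$. So is $[\vp]_{G'}$, as one sees by approximating $\vp$ by integers. The logarithms of $G$ and $G'$ first differ by $(H_k/p)T^{p^k}$. Hence $G\equiv G'$ in degrees below $p^k$, and
\[
 [\vp]_G(T)\equiv[\vp]_{G'}(T)+(\pi_k/p)H_kT^{p^k}\mod T^{p^k+1}.
\]
Only one summand in \eqref{pseries} is linear in $T$, so modulo $T^{p^k+1}$ that sum may be formed in $G'$. Comparing coefficients of $T^{p^k}$ completes the induction.
\end{proof}

After choosing a $p$-typical coordinate, we may therefore write $\BG$ as the reduction of $F_{v,0}$ for a sequence $v$ of Teichm\"uller elements of $W$. By \eqref{pseries} we have $v_1=\dots=v_{n-1}=0$, and $v_n$ is a unit. Put
\[
 u=(u_1,\dots,u_{n-1},v_n,v_{n+1},\dots).
\]
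Then $F=F_{u,0}$ satisfies the hypothesis of (F1), and we take it as the universal deformation over $E_0=W\ps{u_1,\dots,u_{n-1}}$.

Call $\BG$ {\em standard} if $v_n=1$ and $v_i=0$ for $i>n$. This can be arranged whenever $\BG$ comes from $\BF_p$ and $[\vp]$ is its $p^n$-power Frobenius, and hence whenever $\kappa$ is algebraically closed. The formal groups of \cite{h2p2} and \cite{p3} are standard, with $\vp=-2$ and $\vp=-3$ respectively.

\subsection{Addition with carries}

We next find the Lubin-Tate parameters of $F_{x,y}$. Let $R$ be a power series ring over $W$ in finitely many variables, and let $R_K$ be the power series ring over $K$ in the same variables. In either ring, let $J$ be the ideal generated by the variables.

\begin{prop}\label{prop:box}
Let $x$ and $y$ be sequences in $R$ with $x\equiv v$ and $y\equiv0$ modulo $J$.
\begin{enumerate}[(i)]
\item For each $m\ge0$, the $n$ equations
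\[
 \ell_k(z,0)=\lambda\,\ell_k(x,y),\qquad mn\le k<mn+n,
\]
have a unique solution in $R_K$ such that $\lambda\equiv1$ and $z\equiv v$ modulo $J$, and $z_i=v_i$ for $i\ge n$.
\item As $m\to\infty$, these solutions converge $p$-adically, coefficient by coefficient, to elements of $R$. Denote the limits by $\lambda(x,y)$ and $x\boxplus y$.
\item There is a $\star$-isomorphism $F_{x,y}\to F_{x\boxplus y,0}$ over $R$ with derivative $\lambda(x,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $L_k=p^{\lceil k/n\rceil}\ell_k$ and
\[
 \Lambda_m(\nu,z_1,\dots,z_{n-1})=\big(\nu L_{mn+i}(z,0)\big)_{0\le i<n}.
\]
The equations in (i) read $\Lambda_m(\lambda^{-1},z)=(L_{mn+i}(x,y))_i$, and they hold modulo $J$.

We compute the Jacobian matrix of $\Lambda_m$ at $(1,v)$ from \eqref{chains}. Only chains with all steps at least $n$ contribute to $L_{mn+i}(v,0)$. These have at most $m$ steps, and for $i=0$ exactly one has $m$ steps. So $L_{mn+i}(v,0)$ is a unit for $i=0$ and lies in $pW$ for $i>0$. The derivative in $z_j$ involves only chains with first step $j$ and all other steps at least $n$. These have at most $m+1$ steps. They have at most $m$ if $j>i$, and exactly one has $m+1$ if $j=i$. Thus the matrix has entries in $W$. Modulo $p$ its first column is a unit followed by zeros, and the complementary block is triangular with units on the diagonal. It lies in $GL_n(W)$, and the formal inverse function theorem gives (i).

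Fix $d\ge1$. A chain that contributes to $\ell_k(z,0)$ in degree less than $d$ in $z_1,\dots,z_{n-1}$ has fewer than $d$ steps shorter than $n$, so it has at most $k/n+d$ steps. Hence the coefficients of $\Lambda_m$ in degrees less than $d$, expanded at $(1,v)$, are bounded independently of $m$. The same holds for its formal inverse, because the Jacobian lies in $GL_n(W)$.

By (F1) there are a sequence $z$ in $R$, with $z_i=v_i$ for $i\ge n$, and a $\star$-isomorphism $\eta\colon F_{x,y}\to F_{z,0}$. Uniqueness over $R/J$ gives $z\equiv v$ and $\eta(T)\equiv T$ modulo $J$. Let $\lambda=\eta'(0)$, and expand $\eta$ as a formal sum of monomials in $F_{z,0}$. The logarithm of $F_{z,0}$ carries $\eta$ to $\lambda\sum_k\ell_k(x,y)T^{p^k}$, so only monomials $t_jT^{p^j}$ occur. Here $t_0=\lambda$, and $t_j\in R$ lies in $J$ for $j>0$. Comparing coefficients gives
\[
 \lambda L_k(x,y)=\lambda^{p^k}L_k(z,0)+p^{\lceil k/n\rceil}\sum_{i<k}\ell_i(z,0)\,t_{k-i}^{p^i}.
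\]
In the finite-dimensional space $R_K/J^d$, only the terms with $p^i<d$ survive in the last sum, so that sum is bounded. Moreover $\lambda^{p^k}\to1$, and $L_k(z,0)$ is bounded. Therefore $L_k(x,y)-\lambda^{-1}L_k(z,0)\to0$. Applying the uniformly bounded maps $\Lambda_m^{-1}$ shows that the solutions in (i) tend to $(\lambda,z)$ modulo $J^d$. This proves (ii) and (iii).
\end{proof}

The proposition applies equally with $\sigma(v)=(v_i^p)_i$ in place of $v$. The construction commutes with substituting series without constant term for the variables. If $x_i=v_i$ for $i\ge n$, then $x\boxplus0=x$ and $\lambda(x,0)=1$.

\begin{rmk}\label{rmk:std}
Suppose that $\BG$ is standard, and that $x_i=v_i$ and $y_i=0$ for $i\ge n$. We then regard $x$, $y$, and $x\boxplus y$ as $(n-1)$-tuples, and no $p$-adic limit is needed. Put $D_k=\pi_k\pi_{k-n}\pi_{k-2n}\cdots$, the product being over positive indices. By \eqref{rec}, $D_k\ell_k-D_{k-n}\ell_{k-n}$ has order at least $p^{k-n+1}$ in $x$ and $y$. So each coefficient stabilizes in
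\[
 \phi_j(x,y)=\lim_{m\to\infty}D_{mn+j}\,\ell_{mn+j}(x,y),\qquad 0\le j<n.
\]
The map $\Phi(z)=\big(\phi_j(z,0)/\phi_0(z,0)\big)_{0<j<n}$ is tangent to the identity. It is a normalization of the period map of \cite{GrH}. Proposition \ref{prop:box} becomes
\begin{equation}\label{box}
 x\boxplus y=\Phi^{-1}\Big(\frac{\phi_1(x,y)}{\phi_0(x,y)},\dots,\frac{\phi_{n-1}(x,y)}{\phi_0(x,y)}\Big),\qquad
 \lambda(x,y)=\frac{\phi_0(x\boxplus y,0)}{\phi_0(x,y)}.
\end{equation}
These series are symmetric in $x$ and $y$ and have coefficients in $\BZ_p$. Their first terms are in the appendix.
\end{rmk}

\subsection{The universal isogeny of degree $p$ and the total power operation}

Take $R=W\ps{a,b_0,\dots,b_{n-2}}$, and set $b_i=v_{i+1}$ for $i\ge n-1$. For $i\ge1$ put
\[
 x_i=b_{i-1},\qquad y_i=a^{p^i}b_i,\qquad x_i'=b_{i-1}^p,\qquad y_i'=ab_i.
\]
Proposition \ref{prop:box} applies to $(x,y)$ with $v$, and to $(x',y')$ with $\sigma(v)$. Define
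\begin{equation}\label{uua}
 u=x\boxplus y,\qquad u'=x'\boxplus y',\qquad \A=a\,\frac{\lambda(x',y')}{\lambda(x,y)}.
\end{equation}
Modulo $a$ we have $u_i\equiv b_{i-1}$, and $\A$ is a unit multiple of $a$. Hence $R=W\ps{u_1,\dots,u_{n-1},\A}$, which we identify with $E_0\ps\A$. Inverting this change of variables defines series $\Psi_i$ and $\varepsilon$ with
\begin{equation}\label{Psi}
 u_i'=\Psi_i(u;\A)\quad(0<i<n),\qquad ab_0=\A\,\varepsilon(u;\A).
\end{equation}

\begin{prop}\label{prop:isog}
Let $S=R/(ab_0-\vp)$.
\begin{enumerate}[(i)]
\item Over $S$, the series $f(T)=aT+_{F_{x',y'}}T^p$ is a homomorphism $F_{x,y}\to F_{x',y'}$. It induces a deformation of Frobenius $F_{u,0}\to F_{u',0}$ with derivative $\A$.
\item This deformation of Frobenius is universal, so that $S_p\cong S$.
\item We have $\Psi_i(u;0)=u_i^p$ and $\varepsilon(u;0)=u_1$. Moreover $(\Psi_{n-1}-u_{n-1}^p)/\A$ is a unit, congruent to $v_n$ modulo $(\m,\A)$.
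\end{enumerate}
\end{prop}

\begin{proof}
The ring $S$ is regular local of dimension $n$, and $p\ne0$ in it. Let operators $\{c\}$, for $c\in S$, and $\tau$ act on the right of $TS[1/p]\ps T$ by $g|\{c\}=g(cT)$ and $g|\tau=g(T^p)$. They are linear and satisfy $\tau\{c\}=\{c^p\}\tau$. Put
\[
 \xi=\{a\}+\tau,\qquad\beta=\sum_{i\ge0}\{b_i\}\tau^i.
\]
Since $ab_0=\vp$, we have
\[
 \beta\xi=\{\vp\}+\sum_{i\ge1}(\{x_i\}+\{y_i\})\tau^i,\qquad
 \xi\beta=\{\vp\}+\sum_{i\ge1}(\{x_i'\}+\{y_i'\})\tau^i.
\]
Let $\ell$ and $\tilde\ell$ be the logarithms of $F_{x,y}$ and $F_{x',y'}$. Equation \eqref{fe} says that $\ell|\beta\xi=\vp\ell$ and $\tilde\ell|\xi\beta=\vp\tilde\ell$. Thus $g=\tilde\ell|\xi$ satisfies $g|\beta\xi=\vp g$. Its coefficients obey the recursion \eqref{rec} with initial value $a$, so $g=a\ell$. That is, $\tilde\ell(f(T))=a\ell(T)$, and $f$ is a homomorphism. It reduces to $T^p$ over $\kappa$. Composing with the $\star$-isomorphisms of Proposition \ref{prop:box} gives (i).

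By (F2) this isogeny is pulled back from the universal one along a local map $S_p\to S$. The image contains $W$, the parameters $u_i$ of the source, and the derivative $\A$. So the map is surjective. Both rings are domains of dimension $n$, and (ii) follows.

The first two identities in (iii) come from setting $a=0$. For the last claim, pass to $R/(p,b_0,\dots,b_{n-2},a^2)=\kappa[a]/(a^2)$. There, by \eqref{pseries}, the lowest term of the $\vp$-series of $F_{x',y'}$ is $av_nT^{p^{n-1}}$. A $\star$-isomorphism preserves this term because $a^2=0$. So $u_{n-1}'=av_n$ in this ring. It follows that in $R$ we have $u'_{n-1}=b_{n-2}^p+a\epsilon$ with $\epsilon\equiv v_n$ modulo the maximal ideal. Finally $\A/a\equiv1$ modulo the maximal ideal, and $(u_{n-1}^p-b_{n-2}^p)/a$ lies in that ideal.
\end{proof}

Since $S_p$ has rank $N$ over $E_0$, the series $\A\varepsilon(u;\A)-\vp$ has Weierstrass degree $N$. Let $w(\A)\in E_0[\A]$ be its Weierstrass polynomial, so that $w(\A)\equiv\A^N$ modulo $\m$. Let $\mu$ be the generator of $\omega=\widetilde E^0S^2$ given by the coordinate $T$. Combining Proposition \ref{prop:isog} with (F2), we obtain the following.

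\begin{cor}\label{cor:total}
The total power operation
\[
 \psi\colon E^0\to E^0B\Sigma_p/I\cong E^0[\A]/\big(w(\A)\big)
\]
is the local homomorphism that restricts to $\sigma$ on $W$ and has $\psi(u_i)=\Psi_i(u;\A)$. On $\omega$ it is given by $\psi(\mu)=\A\mu$.
\end{cor}

\section{Individual power operations}\label{sec:individual}

\subsection{Composites of two isogenies}

Composable pairs of deformations of Frobenius are classified by $S_{p,p}=S_p\otimes_{E_0}S_p$, where $E_0$ acts on the left factor through $\psi$. Write $X=\A\otimes1$ and $Y=1\otimes\A$. Then $S_{p,p}$ is a quotient of $P=E_0\ps{X,Y}$, and it is free over $E_0$ on the $X^iY^j$ with $0\le i,j<N$. Composition gives a map $S_{p^2}\to S_{p,p}$, whose cokernel we now compute.

Consider the two elements
\begin{equation}\label{cz}
 c=XY,\qquad z=v_n^{-p}\,\Psi_{n-1}^\sigma\big(\Psi(u;X);Y\big)
\end{equation}
of $P$, where the superscript means that $\sigma$ is applied to the coefficients. The first represents the derivative of the composite isogeny. The second represents, up to a constant, the last Lubin-Tate parameter of its target. Hence $P'=E_0\ps{c,z}$ maps into the image of $S_{p^2}$.

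Give $X$ weight 1 and $Y$ weight $p$. By Proposition \ref{prop:isog}(iii),
\begin{equation}\label{lead}
 z\equiv Y+X^p+(\text{terms of higher weight})\mod\m.
\end{equation}
So $P/(\m,c,z)$ has basis $1,X,\dots,X^p$. A finite local map between regular local rings of equal dimension is flat. Thus $P'$ is a power series ring on $c$ and $z$, and $P$ is free over it on $1,X,\dots,X^p$. Write
\[
 w(X)=r_0+r_1X+\dots+r_pX^p,\qquad r_k\in P',
\]
and define the $E_0$-module
\[
 \CR=P/(P'+r_0P+r_1P).
\]

\begin{defn}
Let $0\le i,j<N$, and let $m$ be determined by $N_m\le j<N_{m+1}$. The pair $(i,j)$ is {\em inadmissible} if $0<i-j\le N-N_{m+1}$. Otherwise it is {\em admissible}.
\end{defn}

\begin{prop}\label{prop:comp}
The module $\CR$ is free over $E_0$ on the monomials $X^iY^j$ with $(i,j)$ inadmissible. The projection $P\to\CR$ induces an isomorphism
\[
 \operatorname{coker}(S_{p^2}\to S_{p,p})\cong\CR.
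\]
\end{prop}

\begin{proof}
Put $B=P'/(r_0,r_1)$ and $\widetilde B=P/(r_0,r_1)=\bigoplus_{k=0}^pBX^k$, so that $\CR=\widetilde B/B$. Let
\[
 M=\sum_{0\le m\le m'\le n-2}p^{m+m'}=\sum_{m=0}^{n-2}p^m(N_{n-1}-N_m).
\]
This is the number of planes in $\BF_p^n$. There are $pM$ inadmissible pairs, since $N-N_{m+1}=p(N_{n-1}-N_m)$.

{\em Step 1: generators.} Reduce modulo $\m$ and pass to the graded ring for the weight filtration. By \eqref{lead} we get $\kappa[X,Y]$ with $c=XY$ and $z=Y+X^p$. It is free over $\kappa[c,z]$ on $1,\dots,X^p$, with $X^{p+1}=zX-c$. Define
\[
 e_0=0,\qquad e_1=1,\qquad e_{m+1}=ze_m^p-c^pe_{m-1}^{p^2}.
\]
From $N_{m+1}=pN_m+1$ we get, by induction on $m\ge1$,
\[
 X^{N_m}=e_mX-ce_{m-1}^p,\qquad e_m\equiv z^{N_{m-1}}\mod c.
\]
As $w(X)\equiv X^N$, the initial forms of $r_1$ and $r_0$ are $e_n$ and $-ce_{n-1}^p$. Let $\mathfrak a\subset\kappa[c,z]$ be the ideal that they generate.

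Put $g_m=c^{N_m}e_{n-m}^{p^m}$ for $0\le m<n$. Then $g_0,g_1\in\mathfrak a$, and the recursion gives
\[
 g_{m+1}=z^{p^{m-1}}g_m-c^{p^{m-1}}g_{m-1}.
\]
So every $g_m$ lies in $\mathfrak a$. We have
\[
 g_m\equiv c^{N_m}z^{N_{n-1}-N_m}\mod c^{N_m+1},\qquad g_{n-1}=c^{N_{n-1}}.
\]
Filter $\kappa[c,z]/\mathfrak a$ by powers of $c$. This filtration is finite, and for $N_m\le j<N_{m+1}$ its $j$th layer is spanned by the $c^jz^l$ with $l<N_{n-1}-N_m$. There are $M$ such monomials in all.

In the same way, the $j$th layer of $\kappa[X,Y]/(\kappa[c,z]+\mathfrak a\kappa[X,Y])$ is spanned by the $c^jz^lX^k$ with $l$ as above and $1\le k\le p$. Since $z^lX^k\equiv X^{pl+k}$ modulo $c$, we may replace these by the $c^jX^{s}$ with $1\le s\le N-N_{m+1}$. Those are exactly the inadmissible monomials. By completeness and Nakayama's lemma, $B$ is generated over $E_0$ by $M$ elements, and $\CR$ is generated by the inadmissible monomials.

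{\em Step 2: points.} Let $\Omega$ be an algebraic closure of the fraction field of $E_0$. By (F2), the $\Omega$-points of $S_{p,p}$ over $E_0$ are the chains $H_1\subset H_2$ of subgroups of orders $p$ and $p^2$ in $F[p^\infty](\Omega)\cong(\BQ_p/\BZ_p)^n$. Call such a chain a {\em flag} if $H_2$ is a plane in $F[p](\Omega)$. The flags give $(p+1)M$ distinct points of $P$.

Fix a plane $H_2$. Its $p+1$ flags restrict to a single point of $P'$. They send $X$ to distinct roots of $w$, because $\A$ generates $S_p$. At that point of $P'$ the polynomial $\sum r_kX^k$ thus has $p+1$ roots, so all the $r_k$ vanish. Different planes give different points of $P'$, since $P$ has rank $p+1$ over $P'$. Hence $B$ has at least $M$ distinct $\Omega$-points, and by Step 1 it is free of rank $M$. Then $\CR$ is free of rank $pM$, and its $pM$ generators form a basis.

{\em Step 3: the cokernel.} The ring $\widetilde B$ is free of rank $(p+1)M$, and the flags are that many distinct points of it. So it embeds in the ring of $\Omega$-valued functions on flags. In particular $P\to\widetilde B$ factors through $S_{p,p}$. The image of an element of $S_{p^2}$ is a function of $H_2$ alone. Write it as a polynomial in $X$ of degree at most $p$ over $B$. Since $X$ takes $p+1$ values over each plane, this polynomial is constant. We obtain a surjection from the cokernel onto $\CR$.

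By (F3) the map $\G[1]\otimes\G[1]\to\G[2]$ is surjective, so its dual $S_{p^2}\to S_{p,p}$ is a split injection. By (F2) the cokernel is free of rank
\[
 N^2-\sum_{0\le m\le m'\le n-1}p^{m+m'}=\sum_{0\le m<m'\le n-1}p^{m+m'}=pM.
\]
The surjection is therefore an isomorphism.
\end{proof}

For $(k,l)$ admissible, define $d_{ij}^{kl}\in E_0$ by the expansion
\begin{equation}\label{d}
 X^kY^l=\sum_{(i,j)\text{ inadmissible}}d_{ij}^{kl}\,X^iY^j\qquad\text{in }\CR.
\end{equation}
Iterating the reductions in Step 1 computes these coefficients modulo any power of $\m$.

\subsection{The operations and their relations}

Let $A$ be a $K(n)$-local commutative $E$-algebra. Its total power operation is a ring homomorphism $\psi\colon A_0\to A_0\otimes_{E_0}S_p$ which extends the one in Corollary \ref{cor:total} \cite[3.23]{cong}.

\begin{defn}
The {\em individual power operations} $Q_0,\dots,Q_{N-1}\colon A_0\to A_0$ are given by
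\[
 \psi(s)=\sum_{k=0}^{N-1}Q_k(s)\,\A^k.
\]
For $g\in E_0\ps\A$, let $\langle g\rangle_k$ be the coefficient of $\A^k$ in the remainder of $g$ on division by $w$.
\end{defn}

\begin{prop}\label{prop:Q}
The $Q_k$ are additive and form a basis of the left $E_0$-module $\G[1]$. They satisfy the following.
\begin{enumerate}[(i)]
\item $Q_k(1)=\delta_{k,0}$ and $Q_k(\mu)=\delta_{k,1}\,\mu$.
\item {\em Commutation relations.} For $g=g(u)\in E_0$,
\[
 Q_k\,g=\sum_{j=0}^{N-1}\big\langle\A^j\,g^\sigma(\Psi(u;\A))\big\rangle_k\,Q_j.
\]
\item {\em Adem relations.} For $(i,j)$ inadmissible,
\[
 Q_iQ_j=-\sum_{(k,l)\text{ admissible}}d_{ij}^{kl}\,Q_kQ_l.
\]
These relations form a basis for the kernel of $\G[1]\otimes_{E_0}\G[1]\to\G[2]$.
\item {\em Cartan formulas.} $Q_k(st)=\sum_{i,j}\langle\A^{i+j}\rangle_k\,Q_i(s)\,Q_j(t)$.
\item {\em The Frobenius congruence.} The operation $Q_0$ represents the Frobenius class of \cite{cong}, and so $Q_0(s)\equiv s^p$ modulo $p$.
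\end{enumerate}
\end{prop}

\begin{proof}
The $Q_k$ are dual to the basis $\A^k$ of $S_p$. Parts (i), (ii), and (iv) follow on expanding $\psi(1)$, $\psi(\mu)$, $\psi(g)\psi(s)$, and $\psi(s)\psi(t)$ by Corollary \ref{cor:total}.

Applying $\psi$ twice sends $s$ to $\sum Q_iQ_j(s)X^iY^j$, so the $Q_i\otimes Q_j$ are dual to the basis $X^iY^j$ of $S_{p,p}$. By (F2), the kernel in (iii) consists of the functionals on $S_{p,p}$ that vanish on $S_{p^2}$. By Proposition \ref{prop:comp}, the coordinate functionals of $\CR$ form a basis for it. By \eqref{d}, the one indexed by $(i,j)$ is $Q_i\otimes Q_j+\sum d_{ij}^{kl}\,Q_k\otimes Q_l$.

Under \cite[Theorem B]{cong}, the Frobenius class is the map $S_p\to E_0/p$ classifying the Frobenius isogeny. That isogeny has derivative zero. So the map kills $\A$, and it equals $Q_0$ modulo $p$.
\end{proof}

\subsection{The presentation of the Dyer-Lashof algebra}

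\begin{defn}
Let $\gamma$ be the graded associative ring generated over $E_0$ by symbols $Q_0,\dots,Q_{N-1}$ of degree 1, subject to the commutation and Adem relations of Proposition \ref{prop:Q}.
\end{defn}

As in \cite{h2p2,p3}, an {\em amplified} ring is one equipped with an operation witnessing the Frobenius congruence. Formally, we mean an algebra over the monad $\mathbb T$ of \cite{cong}. By \cite[Theorem A]{cong}, the $p$-torsion-free ones are precisely the $p$-torsion-free $\omega$-twisted $\BZ/2$-graded $\G$-rings that satisfy the congruence in degree 0.

\begin{thm}\label{thm:main}
Let $E$ be the Morava $E$-theory of any formal group of height $n\ge2$ over any perfect field of characteristic $p$. Then $\gamma\cong\G$. The coproduct and the action on $\omega$ are given by Proposition \ref{prop:Q}(iv) and (i), the Frobenius class is $Q_0$, and the $Q_kQ_l$ with $(k,l)$ admissible form a basis of $\G[2]$.

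Consequently, for every $K(n)$-local commutative $E$-algebra $A$, the ring $A_*$ is an $\omega$-twisted $\BZ/2$-graded amplified $\gamma$-ring. If $A=L_{K(n)}\mathbb P_E(\Sigma^dE)$ is free on one generator of degree $d$, then $A_*$ is the $\m$-adic completion of the free such ring on a generator of degree $d$.
\end{thm}

\begin{proof}
The commutation relations describe the right $E_0$-action on the free left module $\G[1]$. Imposing them alone therefore gives the tensor algebra of the bimodule $\G[1]$. By Proposition \ref{prop:Q}(iii), the Adem relations span the kernel of the map from this tensor algebra to $\G$ in degree 2. So $\gamma\cong\G$ by (F3). The remaining claims about $\G$ are in Proposition \ref{prop:Q}. With $\G$ in place of $\gamma$, the statements about $A_*$ are Rezk's \cite{cong}.
\end{proof}

\section{Polynomial models}\label{sec:poly}

Suppose that $\BG$ is standard. If $\boxplus$ were $+$ in \eqref{uua}, we would have $u_i=b_{i-1}+a^{p^i}b_i$. Eliminating the $b_i$ would then give
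\begin{equation}\label{naive}
 \vp-u_1a+u_2a^{N_2}-\dots+(-1)^na^{N_n}=0.
\end{equation}
We show that this model is correct in suitable coordinates exactly when $n=2$.

\subsection{Height 2}

\begin{thm}\label{thm:two}
Let $\BG$ be standard of height 2. There are a coordinate $h$, with $E_0=W\ps h$, and a unit multiple $d$ of $\A$ such that
\[
 S_p=E_0[d]/(d^{p+1}-hd+\vp),\qquad\psi(h)=d+(h-d^p)^p.
\]
Define $Q_0,\dots,Q_p$ using the basis $d^k$. Then $\G$ is presented by the commutation relations determined by $Q_kg=\sigma(g)Q_k$ for $g\in W$ and by
\begin{align*}
 Q_0h&=\sum_{j=0}^p\vp^jh^{p-j}Q_j-\vp Q_p,\\
 Q_kh&=Q_{k-1}+\delta_{k,1}\,hQ_p-\sum_{j=0}^{k-1}\vp^{p-k+j}h^{k-1-j}Q_j\qquad(1\le k\le p),
\end{align*}
together with the Adem relations
\[
 \sum_{j=0}^{p-k}\vp^jQ_{k+j}Q_j=\sum_{j-i>p-k}\vp^{p-k+i}\,h^{j-i-(p-k)-1}\,Q_iQ_j\qquad(1\le k\le p).
\]
\end{thm}

For $p=2$ and $\vp=-2$ these are the relations of \cite{h2p2}.

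\begin{proof}
By Remark \ref{rmk:std} we may work in $S=\BZ_p\ps{a,b}/(ab-\vp)$, where $b=b_0$, and extend scalars to $W$ afterwards. Let $\n=(a,b)$ be the maximal ideal, and let a bar denote the involution exchanging $a$ and $b$. We have $u=b\boxplus a^p$ and $\psi(u)=b^p\boxplus a=\bar u$. So $\psi(h)=\bar h$ for every $h\in\BZ_p\ps u$.

Consider pairs $(d,h)$ with $d\in aS^\times$ and $d\bar d=\vp$, and with $h\in\BZ_p\ps u$ congruent to $u$ modulo $(p,u)^2$. We seek a pair whose error $\rho=h-\bar d-d^p$ is zero. Since $x\boxplus y\equiv x+y$ modulo $xy$, the pair $(a,u)$ has $\rho\in pS\cap\n^3$.

Suppose that $\rho\in pS\cap\n^q$ with $q\ge3$. The graded ring of $S$ is the polynomial ring $\BF_p[d,\bar d]$, in which $\vp$ has class $d\bar d$. Hence modulo $\n^{q+1}$ the error is a sum of terms $t\,d^i\bar d^j$ with $t\in\BZ$, $i,j\ge1$, and $i+j=q$. We remove these one at a time.

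If $j\ge i$, replace $h$ by $h-t\vp^ih^{j-i}$. As $h\equiv\bar d$ modulo $\n^2$, this removes the term, and it keeps $\rho$ in $pS$.

If $i>j$, put $\epsilon=(1+td^i\bar d^{j-1})/(1+t\bar d^id^{j-1})$, so that $\epsilon\bar\epsilon=1$. Make the replacements
\[
 d\mapsto d/\epsilon,\qquad\bar d\mapsto\bar d\epsilon,\qquad h\mapsto h/(1+t\vp^{j-1}h^{i-j+1}).
\]
Modulo $\n^{q+1}$, the element $\bar d$ changes by $td^i\bar d^j-td^{j-1}\bar d^{i+1}$, the element $h$ changes by $-td^{j-1}\bar d^{i+1}$, and $d^p$ is unchanged. So the term is removed. We check that $\rho$ stays in $pS$. If $j\ge2$, nothing changes modulo $p$. If $j=1$, use the embedding of $S/p$ in $S/(d)\times S/(\bar d)$. In the first factor $h=\bar d$, and both become $\bar d/(1+t\bar d^i)$. In the second $h=d^p$, and both become $d^p/(1+td^{pi})$, because $t^p\equiv t$ modulo $p$.

These steps change $d$ within $\n^q$ and change $h$ within $(p,u)^{\lceil q/2\rceil}$. They therefore converge to a pair with
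\[
 h=\bar d+d^p,\qquad\psi(h)=d+\bar d^p,\qquad d\bar d=\vp.
\]
As $d$ is a unit multiple of $\A$, the elements $1,d,\dots,d^p$ form a basis of $S_p$. This proves the first assertion. By induction on $m$,
\begin{equation}\label{dbar}
 \bar d^m=h^m-\sum_{l=0}^{m-1}\vp^lh^{m-1-l}d^{p-l}\qquad(0\le m\le p).
\end{equation}
The commutation relations come from expanding $d^j\psi(h)=d^{j+1}+\vp^j\bar d^{p-j}$ by \eqref{dbar}.

In the proof of Proposition \ref{prop:comp} there is now only one plane, namely $F[p]$. So $B=E_0$, and $\widetilde B$ is the image of $S_{p,p}$ in the functions on the $p+1$ flags. The involution exchanges the operators $\xi$ and $\beta$ in the proof of Proposition \ref{prop:isog}, so $\bar f\circ f=[\vp]$. Thus the second isogeny of a flag is $\bar f$. It follows that $\widetilde B\cong S_p$, with $d\otimes1\mapsto d$ and $1\otimes d\mapsto\bar d$, and that $\CR\cong S_p/E_0$. The Adem relations therefore state that the coefficients of $d,\dots,d^p$ in $\sum d^i\bar d^j\,Q_iQ_j$ vanish. Using $d\bar d=\vp$ and \eqref{dbar}, we get the stated formula.
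\end{proof}

\subsection{Greater heights}

At heights above 2, the model \eqref{naive} already fails modulo $p$. Its signs can be absorbed into the coordinates, so we omit them.

\begin{thm}\label{thm:no}
Let $\BG$ be any formal group of height $n\ge3$. There are no coordinates $h_1,\dots,h_{n-1}$, with $E_0=W\ps{h_1,\dots,h_{n-1}}$, for which
\[
 S_p/p\cong(E_0/p)[a]\big/\big(a^{N_n}+h_{n-1}a^{N_{n-1}}+\dots+h_1a\big)
\]
as $E_0$-algebras.
\end{thm}

\begin{proof}
Suppose that there are. Let $L$ be a separable closure of the fraction field of $E_0/p$. The differentials $dh_i$ form a basis of $\Omega^1_L$. For each of the two algebras, we determine the fields generated over $L$ by its $\overline L$-points.

On the right, write a point as $a=t^{p-1}$ and put $h_n=1$. Then $\zeta=t^p$ is a root of the separable additive polynomial $\sum_{i=1}^nh_i\zeta^{p^{i-1}}$. So $\zeta\in L$, and the field is $L(\zeta^{1/p})$. These roots form an $\BF_p$-vector space of dimension $n-1$, and
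\[
 h_1\,d\zeta=-\sum_{i<n}\zeta^{p^{i-1}}dh_i.
\]
By Moore's determinant, roots that are independent over $\BF_p$ have differentials that are independent over $L$.

On the left, $\BF_p^\times$ acts on $T$ through Teichm\"uller scalars, so $S_p$ is generated by $T^{p-1}$. Modulo $p$ we have $[\vp]_F(T)=V(T^p)$ for a homomorphism $V\colon F^{(p)}\to F$ with derivative $u_1\neq0$. The roots $\theta$ of $V$ are thus simple and lie in $L$, and the fields are the $L(\theta^{1/p})$.

For $s\in L$, the field $L(s^{1/p})$ determines the subspace $L\,ds$ of $\Omega_L^1$. So the subspaces $L\,d\theta$ are the same as the subspaces $L\,d\zeta$.

By \eqref{rec} we have $p^k\ell_k(u,0)\equiv g^{N_k}$ modulo $p$, where $g=(p/\vp)u_1$. The invariant differential of $F^{(p)}$ therefore pulls back along $\theta$ to
\[
 \chi_\theta=\sum_{k\ge0}g^{pN_k}\theta^{p^k-1}d\theta=(1+s^p\theta^{p-1})\,d\theta,\qquad
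 s=\sum_{k\ge1}g^{N_k}\theta^{p^{k-1}-1}.
\]
The sums converge in the finite local $E_0/p$-algebra generated by the roots of $V$, and $s$ is a unit multiple of $g$ there. The form $\chi_\theta$ is closed, and it spans $L\,d\theta$. By invariance it is additive in $\theta$ for the group law of $F^{(p)}$. The Cartier operator sends it to $s\,d\theta$, so it is not exact unless it is zero.

Since $n\ge3$, we can choose independent roots $\zeta_1$ and $\zeta_2$. Choose $\theta_i$ with $\chi_{\theta_i}=c_i\,d\zeta_i$ and $c_i\in L^\times$. By additivity, $c_1d\zeta_1+c_2d\zeta_2=c\,d\zeta_3$ for some root $\zeta_3$ and some $c\in L^\times$. The independence statement forces $\zeta_3=m_1\zeta_1+m_2\zeta_2$ with $m_i\in\BF_p$. Then $c_i=m_ic$. As the $\chi_{\theta_i}$ are closed, $dc\wedge d\zeta_1=dc\wedge d\zeta_2=0$, and so $dc=0$. Hence the nonzero form $\chi_{\theta_1}=d(m_1c\,\zeta_1)$ is exact, a contradiction.
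\end{proof}

\section{The $K(1)$-local operation}\label{sec:K1}

Return to a general $\BG$, and let $E'=L_{K(1)}E$, so that $E'_0=E_0[u_1^{-1}]^\wedge_p$. The transfer quotient of $(E')^0B\Sigma_p$ is $E'_0$. The total power operation of $E'$ is thus a single operation $\psi'$, which lifts Frobenius.

\begin{cor}
The operation $\psi'$ restricts to $\sigma$ on $W$, and
\[
 \psi'(u_i)=u_i^p+\sum_{m\ge1}\frac{\vp^m}{m}\,[\A^{m-1}]\Big(\varepsilon(u;\A)^{-m}\,\frac{\partial\Psi_i}{\partial\A}(u;\A)\Big),
\]
where $[\A^{m-1}]$ extracts a coefficient in $E_0[u_1^{-1}]\ps\A$.
\end{cor}

\begin{proof}
By naturality, $\psi'$ restricts on $E_0$ to $\psi$ followed by an $E_0$-algebra map $S_p\to E'_0$. Let $\A_0$ be the image of $\A$. In $(E')^0S^2$ we have $\A_0\mu=\psi'(\mu)\equiv\mu^p=0$ modulo $p$, so $\A_0\in pE_0'$. By \eqref{Psi} it solves $\A=\vp/\varepsilon(u;\A)$, where $\varepsilon(u;0)=u_1$ is invertible. Lagrange inversion now gives the stated formula for $\Psi_i(u;\A_0)$.
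\end{proof}

\appendix
\section{Low-order terms and an example at height 3}

Let $\BG$ be standard with $n\ge3$. Put $s_j=x_j+y_j$ and $C_j=(x_j^p+y_j^p-s_j^p)/\pi_1$, with $C_0=0$. Modulo terms of degree at least $p+3$, formula \eqref{chains} gives $\phi_1\equiv s_1$ and
\[
 \phi_0\equiv1+\frac{s_1(x_{n-1}^p+y_{n-1}^p)}{\pi_1},\qquad
 \phi_j\equiv s_j+\frac{s_1(x_{j-1}^p+y_{j-1}^p)}{\pi_1}\quad(1<j<n).
\]
To the same order, \eqref{box} yields
\begin{equation}\label{low}
 (x\boxplus y)_j\equiv s_j+s_1(C_{j-1}-s_jC_{n-1}),\qquad\lambda(x,y)\equiv1-s_1C_{n-1}.
\end{equation}
Fix an integer $e$, and give $x_i$ and $y_i$ weight $eN_i$. By \eqref{rec}, $\ell_k$ is homogeneous of weight $eN_k$ modulo $N$. So $(x\boxplus y)_j$ has weight $eN_j$ and $\lambda$ has weight $0$, modulo $N$.

Now take $n=3$ and $p=2$, and work modulo 2. Give $a$, $b_0$, and $b_1$ the weights 2, 5, and 1. Each series in \eqref{uua} is then homogeneous modulo 7. From \eqref{low} we find $\lambda(x,y)\equiv1$ and $\lambda(x',y')\equiv1+a^2b_1^3$ in weights below 14. In weights below 16 we get
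\[
 \A\equiv a+a^3b_1^3,\qquad
 \Psi_2\equiv a+b_1^2+a^2b_1^3(a+b_1^2)\equiv\A+u_2^2+u_2^5\A^2.
\]
Homogeneity also gives $\Psi_1(0;X)\equiv0$ modulo $X^5$ and $\Psi_2(0;X)\equiv X$ modulo $X^8$. Modulo $\m$, and with the weights of Section \ref{sec:individual}, formula \eqref{cz} becomes
\[
 z=Y+X^2+X^5Y^2+(\text{terms of weight at least }16).
\]
The initial forms of $r_0$ and $r_1$ generate the ideal $(X^7,\ Y^3+X^4Y+X^6)$, which contains every monomial of weight above 10. Their further terms have weight at least 13. So this ideal defines $\widetilde B/\m$. The subring $B/\m$ has basis
\[
 1,\quad Y+X^2+X^5Y^2,\quad XY,\quad Y^2+X^4,\quad XY^2+X^3Y,\quad X^2Y^2,\quad X^6Y+X^4Y^2.
\]
Reading off the coefficients in \eqref{d}, we obtain the fourteen Adem relations modulo $\m\G$:
\begin{align*}
 Q_1Q_0&\equiv0, & Q_2Q_1&\equiv0, & Q_3Q_2&\equiv0,\\
 Q_2Q_0&\equiv Q_0Q_1, & Q_3Q_1&\equiv Q_1Q_2, & Q_4Q_2&\equiv Q_2Q_3+Q_6Q_1,\\
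 Q_3Q_0&\equiv0, & Q_4Q_1&\equiv Q_0Q_3, & Q_5Q_2&\equiv Q_1Q_4+Q_0Q_1,\\
 Q_4Q_0&\equiv Q_0Q_2, & Q_5Q_1&\equiv Q_1Q_3, & Q_6Q_2&\equiv Q_2Q_4+Q_0Q_5,\\
 Q_5Q_0&\equiv0,\\
 Q_6Q_0&\equiv Q_0Q_3.
\end{align*}
The term $Q_0Q_1$ in the relation for $Q_5Q_2$ comes from the carries in \eqref{low}.

\end{document}
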